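\documentclass{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{algorithm}{Algorithm}[section]

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\spn}{span}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PF}{\mathcal{P}_{\F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\one}{\mathbf{1}}

\title{Combinatorial Markov Search Beyond the Correlation Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Combinatorial Markov Search (CMS), each of $n$ alternatives is explored through its own costly Markov decision process, and a feasible subset is selected.
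Bowers, Lindgren and Waggoner gave a $(1/2-\epsilon)$-approximation for matroid constraints.
Chawla, Christou and Dang improved this to $1-1/e\approx0.632$, the best possible against the ex-ante benchmark that both papers use.
We give a polynomial-time $0.7$-approximation for every matroid.
It chooses an order and visits each alternative at most once.
For identical alternatives we obtain $0.7454\ldots-\epsilon$, which is optimal among algorithms that never revisit an alternative.
We first show that every ordinary prophet inequality, ex-ante or not, transfers to CMS.
We then prove new free-order prophet inequalities for matroids.
The algorithm also gives a posted-price mechanism with Price of Anarchy $0.7$.
\end{abstract}

\section{Introduction}

Finding out what an option is worth often takes a sequence of costly decisions, each depending on the results so far.
Bowers, Lindgren and Waggoner~\cite{BLW} model such an option as a \emph{Markov Search Process} (MSP), a finite acyclic decision process with costly actions and rewards at terminal states.
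In \emph{Combinatorial Markov Search}, CMS$(\F)$, an algorithm interleaves the exploration of $n$ independent MSPs and claims a set of them from a family $\F$.
It seeks to maximize the expected rewards claimed minus the costs paid.

The problem is NP-hard even when only one alternative may be claimed~\cite{FLL,BLW}.
For matroids, \cite{BLW} gives an efficient $(\frac12-\epsilon)$-approximation, and Chawla, Christou and Dang~\cite{CCD} give $1-1/e$, the best previous guarantee we know of.
Both compare against the \emph{ex-ante} optimum, which need only be feasible in expectation.
That comparison cannot give more.
If one may claim one of $n$ independent Bernoulli$(1/n)$ rewards, the ex-ante optimum is $1$ and the true optimum tends to $1-1/e$.
We pass this barrier by using a smaller benchmark.

\subsection{Main Results}

An \emph{online} algorithm finishes with each alternative before starting the next.
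The order may be \emph{given}, uniformly \emph{random}, or \emph{free}, meaning chosen by the algorithm.
Theorem 1.1 of \cite{BLW} turns an ex-ante prophet inequality into a possibly exponential-time online algorithm for CMS.
Our first result drops the ex-ante hypothesis and preserves efficiency.

\begin{theorem}[Online Approximation]\label{thm:reduction}
Let $\F$ be a nonempty downward-closed set system.
In each of the three order models, an $\alpha$ prophet inequality for $\F$ yields an online $\alpha$-approximation for CMS$(\F)$.
If the prophet algorithm runs in polynomial time on explicitly listed distributions, it also yields an online $(\alpha-\epsilon)$-approximation in time polynomial in the input size and $1/\epsilon$.
\end{theorem}

Known prophet inequalities give only a very small gain through this theorem.
The best ratio we know of for general matroids, even in free order, is the recent $1-1/e+1.14\cdot10^{-6}$ of Esfandiari and Hajiaghayi~\cite{EH}, which holds in random order.
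We prove a free-order ratio of $0.7$ and obtain our main result.

\begin{theorem}[Efficient Approximation]\label{thm:main}
For every matroid $\F$, there is a randomized polynomial-time $0.7$-approximation for CMS$(\F)$.
The algorithm is online, and it chooses its order and all of its local policies before exploring.
\end{theorem}

Some control of the order is needed, since $\frac12$ is optimal in a given order.
Even in free order, no online algorithm beats the Hill--Kertz constant $\Gamma=0.7454\ldots$~\cite{HK,Kertz}, defined by
\begin{equation}\label{eq:kertz}
\int_0^1\frac{dp}{p(1-\ln p)+1/\Gamma-1}=1.
\end{equation}
We do not close the gap between $0.7$ and $\Gamma$ in general.
We do close it when the alternatives are independent copies of one process.

\begin{theorem}[Identical Alternatives]\label{thm:iid}
Let $\F$ be a matroid and suppose the MSPs are identical.
There is a free-order online $(\Gamma-\epsilon)$-approximation running in time polynomial in the input size and $1/\epsilon$.
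No online algorithm guarantees a constant larger than $\Gamma$, even for single selection.
\end{theorem}

\paragraph{Mechanism Interpretation.}
In the CMS$(\F)$-Auction problem of \cite{BLW}, each MSP is explored privately by a strategic buyer.
That paper obtains Price of Anarchy $\frac12$.
Our local policies can be induced by posted prices, which gives the following.

\begin{corollary}\label{cor:poa}
For every matroid $\F$, the CMS$(\F)$-Auction problem has a polynomial-time sequential posted-price mechanism with Price of Anarchy $0.7$.
\end{corollary}

\subsection{Techniques}

\paragraph{Surrogate Values.}
Following Whittle~\cite{Whittle} and Chawla, Christou, Harlev and Scully~\cite{CCHS}, we summarize each MSP by a random variable that gives a buyer the same utility at every price.
A prophet who sees these variables does at least as well as any CMS algorithm.
An algorithm cannot observe them, but it can exactly simulate one threshold test on each.
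An online algorithm needs nothing more.

\paragraph{Two Sets of Thresholds.}
We give each alternative a threshold and visit the alternatives greedily.
The first choice of thresholds is random and comes from an optimal stopping equation.
We analyze it by a correlation-gap argument.
The second choice is deterministic, and we analyze it by evaluating it on the prophet's own set.
The main new step is an inequality for each alternative separately: its contribution to the prophet is at most its contribution to the first bound plus $0.427$ times its contribution to the second.
Mixing the two choices gives $1/1.427>0.7$.

\section{Notation And Preliminaries}

\subsection{The Combinatorial Markov Search Problem}

\begin{definition}[MSP, CMS~\cite{BLW}]
An MSP has finitely many states, one of which is the start state.
Each nonterminal state $s$ has finitely many actions.
Action $a$ costs $C(a,s)\ge0$ and moves the process to a state drawn independently from $P(\cdot\,;a,s)$.
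The graph of possible transitions is acyclic, and each terminal state $s$ carries a reward $V(s)\ge0$.

An instance of CMS$(\F)$ consists of known, independent MSPs $\M_1,\dots,\M_n$.
At each step an algorithm takes an action in some MSP, claims the reward of an MSP in a terminal state, or halts.
The claimed set must always lie in $\F\subseteq2^{[n]}$.
\end{definition}

The \emph{performance} on an MSP is the reward claimed from it minus the costs paid in it, and \emph{welfare} is total performance.
We write $\OPT$ for the largest expected welfare of any algorithm, however adaptive.
An \emph{$\alpha$-approximation} has expected welfare at least $\alpha\,\OPT$.
We assume every singleton is feasible, since other alternatives can be ignored.
Inputs are rational, matroids are given by independence oracles, and algorithms may flip coins of rational bias.

A \emph{policy} $\rho$ is an algorithm for one MSP, and $\Perf^\rho$ is its performance.
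For a price $\tau\ge0$, the single-agent utility problem of \cite{BLW} has value
\[
\Val_i(\tau)=\max_{\rho\text{ on }\M_i}\bigl\{\E[\Perf^\rho]-\tau\Pr[\rho\text{ claims}]\bigr\}.
\]
We call the expression in braces, as a function of $\tau$, the \emph{line} of $\rho$.
Define $\Val_{i,s}$ likewise for the process started at $s$.
At a terminal state it equals $(V_i(s)-\tau)^+$, and elsewhere
\begin{equation}\label{eq:bellman}
\Val_{i,s}(\tau)=\max\Bigl\{0,\ \max_a\Bigl(\E_{s'\sim P_i(\cdot;a,s)}\Val_{i,s'}(\tau)-C_i(a,s)\Bigr)\Bigr\}.
\end{equation}
So backward induction finds an optimal deterministic policy at any price, and its line, in polynomial time.

\subsection{Prophets and Matroids}

For independent nonnegative variables $X=(X_1,\dots,X_n)$, let
\[
G(X)=\E\max_{F\in\F}\sum_{i\in F}X_i .
\]
An \emph{$\alpha$ prophet inequality} is an algorithm that knows the distributions, sees the values one at a time, irrevocably accepts a feasible set, and earns at least $\alpha G(X)$ in expectation.
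For a single variable $Y\ge0$ and $x\in[0,1]$, let
\[
f_Y(x)=\int_0^\infty\min\{x,\Pr[Y>v]\}\,dv=\min_{\tau\ge0}\bigl\{\tau x+\E(Y-\tau)^+\bigr\}.
\]
This concave function is the contribution to $\E Y$ of the top $x$ quantile.
In particular, $\E[Y\one_D]\le f_Y(\Pr[D])$ for every event $D$.

When $\F$ is a matroid with rank function $r$, let $\PF$ be the convex hull of the indicator vectors of its independent sets.
Every $q\in\PF$ satisfies $q(S):=\sum_{i\in S}q_i\le r(S)$.
Let $R(z)$ be the expected rank of a set containing each $i$ independently with probability $z_i$.
The greedy algorithm selects a basis of every upper level set, so
\begin{equation}\label{eq:layers}
G(X)=\int_0^\infty R\bigl(\Pr[X_1>w],\dots,\Pr[X_n>w]\bigr)\,dw .
\end{equation}

\section{Reducing Combinatorial Markov Search to Ordinary Prophet Inequalities}

This section proves Theorem~\ref{thm:reduction}.
We bound $\OPT$ by a prophet's value, and then show how to simulate online algorithms on the prophet's instance.

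\subsection{The Surrogate Benchmark}

The function $\Val_{i,s}$ is a maximum of finitely many lines with slopes in $[-1,0]$, and it vanishes for large $\tau$.
Hence there is a finitely supported variable $W_{i,s}\ge0$ with
\[
\Val_{i,s}(\tau)=\E(W_{i,s}-\tau)^+\qquad\text{for all }\tau\ge0 .
\]
Its tail $\Pr[W_{i,s}>\tau]$ is minus the right derivative of $\Val_{i,s}$.
At a terminal state, $W_{i,s}=V_i(s)$.
Write $W_i$ for the variable of the start state, and take the variables of different MSPs to be independent.
The next lemma is a form of the Whittle integral bound~\cite{Whittle,BS,CCHS}.
We include a proof for completeness.

\begin{lemma}\label{lem:whittle}
Let $X_1,\dots,X_n\ge0$ be independent, with $\Val_i(\tau)\le\E(X_i-\tau)^++\delta$ for all $i$ and $\tau\ge0$.
Then $\OPT\le G(W)\le G(X)+n\delta$.
\end{lemma}
\begin{proof}
Fix nonnegative weights $w_j$ for $j\ne i$.
As $\F$ is downward-closed, there are $c,\tau\ge0$ depending only on these weights such that
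\begin{equation}\label{eq:hinge}
\max_{F\in\F}\sum_{j\in F}w_j=c+(w_i-\tau)^+\qquad\text{for all }w_i\ge0 .
\end{equation}
Let $\Phi(s_1,\dots,s_n)=G(W_{1,s_1},\dots,W_{n,s_n})$.
By \eqref{eq:hinge} and \eqref{eq:bellman}, the expected increase in $\Phi$ from any action is at most its cost.
So, under any algorithm, $\Phi$ minus the costs paid is a supermartingale, with a bounded number of steps.
It starts at $G(W)$.
When the algorithm halts, $\Phi$ is at least the claimed reward, because the claimed set is feasible and its MSPs are in terminal states.
Thus $\OPT\le G(W)$.

Now replace $W_i$ by $X_i$, one coordinate at a time.
By \eqref{eq:hinge}, each replacement lowers $G$ by at most $\delta$.
\end{proof}

\subsection{Simulating a Prophet Algorithm}

\begin{definition}[Proxy]
A finitely supported $X_i\ge0$ is a \emph{proxy} for $\M_i$ if, for each $x\in[0,1]$, there is a policy $\rho_i(x)$ that has expected performance $f_{X_i}(x)$, reports \emph{success} with probability $x$, and claims only when it reports success.
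\end{definition}

\begin{lemma}\label{lem:proxy}
Each $W_i$ is a proxy for $\M_i$.
Moreover, in time polynomial in the input size and $1/\epsilon$, one can compute explicitly listed proxies $X_i$, with their policies, such that $G(X)\ge(1-\epsilon)\OPT$.
\end{lemma}
\begin{proof}
Take any finite list of policies for $\M_i$ that includes halting immediately.
The maximum of their lines on $[0,\infty)$ has the form $\E(X_i-\tau)^+$.
Each linear piece of this function is $\tau\mapsto f_{X_i}(x)-\tau x$, where $x=\Pr[X_i>\tau]$ on that piece.
The listed policy with this line serves as $\rho_i(x)$, reporting success exactly when it claims.
Between consecutive such values of $x$, the function $f_{X_i}$ is linear, so we randomize between the two policies.
For $x\ge\Pr[X_i>0]$ it is constant, so we add reports of success without a claim.
Thus $X_i$ is a proxy.
Listing all deterministic policies gives $W_i$.

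For the efficient version, let $U=\max_i\Val_i(0)\le\OPT$.
If $U=0$, then $\OPT=0$ by Lemma~\ref{lem:whittle}.
Otherwise set $\delta=\epsilon U/n$.
Start with the interval $[0,\max_sV_i(s)]$, and keep bisecting any interval on which $\Val_i$ drops by more than $\delta$.
At most $n/\epsilon$ intervals are split at each depth.
The depth is polynomial because $\Val_i$ is $1$-Lipschitz.
List an optimal policy at every endpoint.
If $\tau$ lies in a final interval with right endpoint $\tau'$, then
\[
\E(X_i-\tau)^+\ge\E(X_i-\tau')^+=\Val_i(\tau')\ge\Val_i(\tau)-\delta .
\]
Beyond the last interval $\Val_i$ vanishes.
Lemma~\ref{lem:whittle} now gives $G(X)\ge\OPT-\epsilon U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Give the prophet algorithm the distributions of proxies $X_1,\dots,X_n$, and draw its random seed.
When it reaches $i$, find the set $D$ of support points that it would accept, by trying each one.
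Run $\rho_i(x)$ on $\M_i$ with $x=\Pr[X_i\in D]$.
On success, feed the prophet algorithm a draw of $X_i$ conditioned on lying in $D$.
Otherwise, feed it a draw conditioned on lying outside $D$.

Given the past, the value fed has the law of $X_i$, so the simulation is faithful.
We claim a subset of what the prophet algorithm accepts, which is feasible.
Our conditional expected performance on $i$ is $f_{X_i}(x)\ge\E[X_i\one\{X_i\in D\}]$, and the right side is its conditional expected reward.
So our expected welfare is at least $\alpha G(X)$.
Take $X=W$ for the first statement and the computed proxies for the second.
\end{proof}

For example, Peng and Tang~\cite{PT} give a computer-assisted proof of a free-order ratio of $0.74500001$ for single selection.
The optimal free-order stopping rule has a polynomial-time approximation scheme~\cite{LPPSS}.
With these results, Theorem~\ref{thm:reduction} gives a polynomial-time $0.745$-approximation for single-selection CMS.

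\section{Efficient Approximation Algorithm}\label{sec:efficient}

We now prove Theorem~\ref{thm:main}.
Fix a matroid $\F$ and independent proxies $X_1,\dots,X_n$.
We delete any alternative whose proxy is identically zero.
Write $f_i=f_{X_i}$ and
\[
x_i(v)=\Pr[X_i>v],\qquad u_i(v)=\E(X_i-v)^+,\qquad m_i(v)=\E[X_i\mid X_i>v]=v+\frac{u_i(v)}{x_i(v)} .
\]
The function $m_i$ is defined where $x_i>0$ and is nondecreasing there.
Also $u_i'=-x_i$, except at finitely many points.

\subsection{Plans}

\begin{definition}[Plan]
A \emph{plan} consists of independent random numbers $\theta_1,\dots,\theta_n\in[0,1]$.
To execute it, draw these numbers and visit the alternatives with $\theta_i>0$ in decreasing order of $f_i(\theta_i)/\theta_i$.
Run $\rho_i(\theta_i)$ if $i$ together with the earlier successes is independent, and otherwise skip $i$.
The plan's \emph{value variables} $\kappa_i$ are independent: given $\theta_i$, we let $\kappa_i=f_i(\theta_i)/\theta_i$ with probability $\theta_i$, and $\kappa_i=0$ otherwise.
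\end{definition}

This is the greedy order used in sequential posted pricing~\cite{CHMS,Yan}.

\begin{lemma}\label{lem:plan}
Executing a plan is feasible and has expected welfare $G(\kappa)$.
\end{lemma}
\begin{proof}
The claimed set is contained in the independent set of successes.
Condition on $\theta$.
Whether $i$ is run is independent of $\M_i$.
So the expected performance on $i$ is $f_i(\theta_i)/\theta_i$ times the probability that $i$ is run and succeeds.
The set of such $i$ is distributed as the output of the greedy algorithm on a set containing each $i$ independently with probability $\theta_i$, with weights $f_i(\theta_i)/\theta_i$.
Its expected weight is $G(\kappa)$.
\end{proof}

Independent \emph{thresholds} $T_i$ define the plan $\theta_i=x_i(T_i)$.
For this plan we may take
\begin{equation}\label{eq:couple}
\kappa_i=m_i(T_i)\,\one\{X_i>T_i\},\qquad\text{with $T$ independent of $X$.}
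\end{equation}

\subsection{A Free-Order Matroid Prophet Inequality}

\paragraph{The first plan.}
We need a non-uniform version of the correlation gap.
Its proof adapts the Poisson clock argument of Calinescu, Chekuri, P\'al and Vondr\'ak~\cite{CCPV}.

\begin{lemma}\label{lem:clock}
If $q\in\PF$ has positive entries and $z\in[0,1]^n$, then $R(z)\ge\sum_iq_i(1-e^{-z_i/q_i})$.
\end{lemma}
\begin{proof}
Let $c_i=z_i/q_i$ and $c=\max_ic_i$.
Give $i$ an independent Poisson clock of rate $q_i$ that runs during $[c-c_i,c]$.
Let $N_t$ be the set of clocks running at time $t$, let $S_t$ be the set that have rung, and let $\phi(t)=\E r(S_t)$.
Since $q(\spn S_t)\le r(S_t)$, for almost every $t$ we have
\[
\phi'(t)=\E\,q(N_t\setminus\spn S_t)\ge q(N_t)-\phi(t).
\]
Hence $\phi(c)\ge\int_0^ce^{t-c}q(N_t)\,dt=\sum_iq_i(1-e^{-c_i})$.
Finally $R(z)\ge\phi(c)$, because $S_c$ contains each $i$ independently with probability $1-e^{-z_i}\le z_i$.
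\end{proof}

Given such a $q$, define $a_i$ by
\begin{equation}\label{eq:a}
\int_0^{a_i}\frac{q_i}{u_i(v)}\,dv=1 .
\end{equation}
A solution with $u_i(a_i)>0$ exists, since $u_i$ vanishes linearly at the top of the support.
This is the classical equation for the optimal stopping value when copies of $X_i$ arrive at Poisson rate $1/q_i$ for one unit of time (see, e.g.,~\cite{Allaart}).
The \emph{first plan} draws $T_i$ with density $q_i/u_i$ on $[0,a_i]$.

On that interval, put $y_i(v)=u_i(a_i)/u_i(v)$.
This function increases to $1$ and satisfies $y_i'=y_ix_i/u_i$, so
\begin{equation}\label{eq:my}
m_i\,y_i'=(v\,y_i)' .
\end{equation}

\begin{lemma}\label{lem:first}
The first plan has expected welfare at least $\sum_iq_ia_i$.
\end{lemma}
\begin{proof}
Fix $i$ and $w\ge0$.
Up to an endpoint, the set $\{v\in[0,a_i]:m_i(v)>w\}$ is an interval $[v_0,a_i]$, where $v_0=a_i$ if the set is empty.
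Thus
\[
\Pr[\kappa_i>w]=\int_{v_0}^{a_i}\frac{q_ix_i(v)}{u_i(v)}\,dv=-q_i\ln y_i(v_0),
\]
and so
\[
1-e^{-\Pr[\kappa_i>w]/q_i}=1-y_i(v_0)=\int_0^{a_i}\one\{m_i(v)>w\}\,y_i'(v)\,dv .
\]
By \eqref{eq:my}, the integral of this over $w$ is $\int_0^{a_i}m_iy_i'\,dv=a_i$.
The claim follows from Lemma~\ref{lem:plan}, equation \eqref{eq:layers} applied to $\kappa$, and Lemma~\ref{lem:clock}.
\end{proof}

\paragraph{The second plan.}
Let $I^*$ be the maximum-weight independent set that the greedy algorithm finds for $X$, with fixed tie-breaking.
Define
\[
h_i(v)=\Pr[i\in I^*,\,X_i>v],\qquad b_i=\max_{v\ge0:\ x_i(v)>0}m_i(v)\,h_i(v).
\]
Then $G(X)=\sum_i\int_0^\infty h_i(v)\,dv$.
The \emph{second plan} uses a deterministic threshold attaining $b_i$.
By the next lemma, it earns at least $\sum_ib_i$.

\begin{lemma}\label{lem:second}
The plan with deterministic thresholds $v_i$ has expected welfare at least $\sum_im_i(v_i)h_i(v_i)$.
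\end{lemma}
\begin{proof}
Use the coupling \eqref{eq:couple}.
As $I^*$ is feasible, $G(\kappa)\ge\E\sum_{i\in I^*}\kappa_i=\sum_im_i(v_i)h_i(v_i)$.
\end{proof}

\paragraph{Combining the plans.}
The following inequality links the two bounds.
It is proved in Appendix~\ref{app:calculus}.

\begin{lemma}\label{lem:calculus}
Let $a,\beta>0$.
Let $y:[0,a]\to(0,1]$ be continuous, piecewise $C^1$ and nondecreasing, with $y(a)=1$.
Let $\chi:[0,a]\to[0,1]$ be measurable, with $\chi\cdot(vy)'\le\beta y'$ almost everywhere.
Then
\[
\int_0^a\bigl(\chi(v)+y(v)-1\bigr)\,dv\le0.427\,\beta .
\]
\end{lemma}

\begin{proposition}\label{prop:two}
Let $\gamma\in(0,1]$, and let $q\in\PF$ have positive entries with $q_i\ge\gamma\Pr[i\in I^*]$ for all $i$.
Then
\[
\gamma\,G(X)\le\sum_iq_ia_i+0.427\sum_ib_i .
\]
\end{proposition}
\begin{proof}
We show that $\gamma\int_0^\infty h_i\le q_ia_i+0.427\,b_i$ for each $i$.
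If $b_i=0$, then $h_i=0$ and this is trivial.
Otherwise put $\chi=\gamma h_i/q_i\in[0,1]$ and $\beta=b_i/q_i$.
Since $h_i\le x_i$, equation \eqref{eq:a} gives
\[
\int_{a_i}^\infty h_i\,dv\le u_i(a_i)=q_i\int_0^{a_i}y_i\,dv .
\]
Therefore
\[
\gamma\int_0^\infty h_i\,dv-q_ia_i\le q_i\int_0^{a_i}(\chi+y_i-1)\,dv .
\]
By \eqref{eq:my} and the definition of $b_i$, we have $\chi\cdot(vy_i)'=\chi m_iy_i'\le\beta y_i'$.
Lemma~\ref{lem:calculus} bounds the right side by $0.427\,q_i\beta=0.427\,b_i$.
\end{proof}

\subsection{The Algorithm}

Both plans depend on the behavior of $I^*$, which we estimate by sampling from the proxies.
This takes no actions in the MSPs.

\begin{algorithm}\label{alg:main}
Let $\epsilon=10^{-4}$.
\begin{enumerate}
\item Compute proxies $X$ with $G(X)\ge(1-\epsilon)\OPT$, using Lemma~\ref{lem:proxy}.
\item Let $\hat q$ be the average indicator vector of $I^*$ over independent samples of $X$.
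By conditional sampling, also estimate $\Pr[i\in I^*\mid X_i>v]$ for every $i$ and every $v\in\{0\}\cup\operatorname{supp}X_i$ with $x_i(v)>0$.
Use enough samples that, with probability at least $1-\epsilon$, these estimates and the entries of $\hat q$ all have error at most $\epsilon/n$.
\item With probability $1/1.427$, execute the first plan with $q_i=(1-\epsilon)\hat q_i+\epsilon/n$, sampling each $\theta_i$ to within total variation distance $\epsilon/n$.
\item Otherwise, execute the plan whose threshold for $i$ maximizes the estimated value of
\[
m_i(v)h_i(v)=f_i(x_i(v))\Pr[i\in I^*\mid X_i>v].
\]
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{(Running time.)}
Polynomially many samples suffice by Hoeffding's inequality.
In step 3, $\theta_i$ depends only on the interval $[v,v')$ between consecutive points of $\{0\}\cup\operatorname{supp}X_i$ that contains $T_i$.
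Taken in increasing order, these intervals have probabilities $\frac{q_i}{x_i(v)}\ln\frac{u_i(v)}{u_i(v')}$, truncated when their sum reaches $1$ (the last untruncated term is infinite).
These can be computed to the required accuracy in polynomial time.

\emph{(Approximation.)}
Suppose the estimates are accurate.
The vector $q$ lies in $\PF$, as a convex combination of $\hat q$ and $(1/n,\dots,1/n)$.
Also $q_i\ge(1-\epsilon)\Pr[i\in I^*]$, so Proposition~\ref{prop:two} applies with $\gamma=1-\epsilon$.

Conditioned on any value of $\theta_i$, alternative $i$ adds between $0$ and $f_i(\theta_i)\le\E X_i\le G(X)$ to $G(\kappa)$.
So the approximate sampling in step 3 loses at most $\epsilon G(X)$ in total.
In step 4, $m_ih_i$ is constant between the listed values of $v$, and each estimate of it has error at most $\epsilon G(X)/n$.
By Lemmas~\ref{lem:first} and~\ref{lem:second}, the expected welfare is at least
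\[
\frac{1}{1.427}\Bigl(\sum_iq_ia_i-\epsilon G(X)\Bigr)+\frac{0.427}{1.427}\Bigl(\sum_ib_i-2\epsilon G(X)\Bigr)\ge\frac{1-3\epsilon}{1.427}\,G(X).
\]
If the estimates are inaccurate, we still execute a plan, which is feasible and has nonnegative expected welfare.
The overall ratio is therefore at least $(1-\epsilon)^2(1-3\epsilon)/1.427>0.7$.
\end{proof}

\subsection{Identical Alternatives}

Identical MSPs receive identically distributed proxies.
In this case, comparing with the prophet's set is enough by itself, provided the plan is random.
Appendix~\ref{app:iid} proves the following.

\begin{proposition}\label{prop:iid}
If the $X_i$ are identically distributed, some plan has $G(\kappa)\ge\Gamma\,G(X)$.
A plan with $G(\kappa)\ge(\Gamma-2\epsilon)G(X)$ can be found with probability at least $1-\epsilon$, in time polynomial in the input size and $1/\epsilon$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:iid}]
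For the algorithm, combine Proposition~\ref{prop:iid} with Lemmas~\ref{lem:proxy} and~\ref{lem:plan}, and rescale $\epsilon$.
For optimality, consider single selection where each MSP reveals an i.i.d.\ reward at no cost.
Then $\OPT$ is the expected maximum, and an online algorithm is a stopping rule.
By \cite{HK,Kertz}, for each $\alpha>\Gamma$ there is an i.i.d.\ instance on which every stopping rule earns less than $\alpha$ times the expected maximum.
By approximation, the instance can be taken to have finite support and rational data.
\end{proof}

\subsection{Application to Mechanism Design}

In the CMS$(\F)$-Auction problem, agent $i$ privately controls $\M_i$, and may explore it after receiving an offer.
Her utility is her performance minus her payment.
Price of Anarchy $\alpha$ means that every Nash equilibrium has expected welfare at least $\alpha\,\OPT$.

\begin{proof}[Proof of Corollary~\ref{cor:poa}]
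Algorithm~\ref{alg:main} only uses policies $\rho_i(x_i(v))$ with $x_i(v)>0$.
Each is a policy listed in Lemma~\ref{lem:proxy}, so it is optimal at a known price $\tau$.

We first remove ties.
Let $D$ be the product of all denominators in the description of $\M_i$.
By acyclicity, the line of a deterministic policy has coefficients in $\frac1D\mathbb Z$.
So every breakpoint of $\Val_i$ has denominator at most $D$.
If $\tau$ has denominator $d$, put $\tau^+=\tau+1/(2dD)$.
There is no breakpoint in $(\tau,\tau^+]$.
Hence all optimal policies at $\tau^+$ have the same line and are also optimal at $\tau$.
We list one of these in Lemma~\ref{lem:proxy}.

The mechanism follows Algorithm~\ref{alg:main}, offering the price $\tau^+$ whenever the algorithm would run the corresponding policy.
An agent cannot affect whether she gets an offer or its price.
By waiting, she secures $\Val_i(\tau^+)$ when offered $\tau^+$, and zero when there is no offer.
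She cannot do better, even conditioned on the mechanism's coins and the earlier agents' play.
So in equilibrium she attains these conditional values almost surely.
Her claim probability and expected performance are then those of the listed policy, and the expected welfare equals that of Algorithm~\ref{alg:main}.
\end{proof}

\section{Related work}

\subsection{Superprocesses and commitment}

The benchmark in Lemma~\ref{lem:whittle} comes from the theory of bandit superprocesses~\cite{Whittle,BS}.
Chawla, Christou, Harlev and Scully~\cite{CCHS} express it through surrogate values.
They use it to study the \emph{commitment gap}, the fraction of $\OPT$ attainable when local decisions are fixed in advance, and their bounds depend on the structure of the processes.
Chawla, Christou and Dang~\cite{CCD} relate this gap to ex-ante free-order prophet inequalities, and they also treat processes with cycles, which we do not.
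Algorithm~\ref{alg:main} commits in advance, so it raises their matroid bound from $1-1/e$ to $0.7$ for MSPs.

\subsection{Prophet inequalities}

For matroids, the optimal ratio in a given order is $\frac12$~\cite{KW}.
The ratio $1-1/e$ was obtained in free order by Yan~\cite{Yan} and in random order in \cite{EHKS,LS}.
Besides their improvement for general distributions, Esfandiari and Hajiaghayi~\cite{EH} obtain $0.6767$ for i.i.d.\ weights in any given order.
Our ratios are larger but need free order, so they do not supersede those results in their own models.

For a single item, Beyhaghi et al.~\cite{BGPPS} beat $1-1/e$ by taking the better of random prices and one fixed price.
Our pair of plans is in the same spirit, with different thresholds and a different analysis.
Correa et al.~\cite{CFHOV} attain $\Gamma$ for i.i.d.\ values using random quantiles, and Proposition~\ref{prop:iid} extends that approach to matroids.

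\subsection{Pandora's box}

When each state has only one action, index policies are optimal under matroid constraints~\cite{Weitzman,GJSS}.
Nonobligatory inspection adds a second action and is NP-hard~\cite{FLL}.
It has approximation schemes for one selection~\cite{FLL,BC} and for $k$ selections~\cite{BHL}.
Those schemes are specific to that inspection model and to cardinality constraints.

\appendix

\section{Proofs for Section~\ref{sec:efficient}}

\subsection{Proof of Lemma~\ref{lem:calculus}}\label{app:calculus}

Replacing $y(v)$ and $\chi(v)$ by $y(\beta v)$ and $\chi(\beta v)$ reduces to the case $\beta=1$.
Extending by $y=1$ and $\chi=0$, we may assume $a\ge\frac12$.
The hypothesis now reads
\begin{equation}\label{eq:hyp}
\chi\,(y+vy')\le y' .
\end{equation}
Put $t=y(\frac12)/2\in(0,\frac12]$.
We bound the integral on each side of $v=\frac12$ in terms of $t$.

\paragraph{The range $v\le\frac12$.}
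Let $\lambda(v)=-\ln(1-v)$ and $\Psi=(1-v)\lambda y$.
By \eqref{eq:hyp}, $y'\ge\chi y/(1-v\chi)$, so
\[
\Psi'=(1-\lambda)y+(1-v)\lambda y'\ge y-\lambda y\,\frac{1-\chi}{1-v\chi}.
\]
Hence
\[
\chi+y-1-\Psi'\le(1-\chi)\Bigl(\frac{\lambda y}{1-v\chi}-1\Bigr).
\]
By convexity, $\lambda(v)\le2v\ln2\le1.4v$.
For $v\le\frac5{12}$, this gives $\lambda y\le1-v$, so the right side is nonpositive.
For $\frac5{12}\le v\le\frac12$, write $d=1-\chi$.
Then $\lambda y\le0.7$ and $1-v\chi\ge(1+d)/2$, so the right side is at most $d(0.4-d)/(1+d)\le0.04$.
Since $\Psi(0)=0$ and $\Psi(\frac12)=t\ln2$,
\begin{equation}\label{eq:left}
\int_0^{1/2}(\chi+y-1)\,dv\le t\ln2+\frac1{300}.
\end{equation}

\paragraph{The range $v\ge\frac12$.}
Let
\[
s=vy,\qquad\zeta=y'/y\ge0,\qquad c=1-t,\qquad\omega=(c-s/2)^+ .
\]
By \eqref{eq:hyp}, $\chi\le\zeta/(1+v\zeta)$.
We also have the identity
\[
(1-\omega)^2\zeta+\frac{\omega^2}{v}-\frac{\zeta}{1+v\zeta}=\frac{\bigl(\omega-(1-\omega)v\zeta\bigr)^2}{v(1+v\zeta)}\ge0 .
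\]
Using $vy'=s\zeta$, $s'/s=1/v+\zeta$ and $2\omega+s\ge2c$, we get
\[
\chi-vy'\le\omega^2\frac{s'}{s}+(1-2\omega-s)\zeta\le\omega^2\frac{s'}{s}-(1-2t)\zeta .
\]
On $[\frac12,a]$, the function $s$ increases from $t$, and $\int\zeta\,dv=-\ln(2t)$.
Integration by parts gives $\int(y-1)\,dv=\frac12-t-\int vy'\,dv$ on this range.
Therefore
\begin{align}
\int_{1/2}^a(\chi+y-1)\,dv
&\le\frac12-t+(1-2t)\ln(2t)+\int_t^{2c}\frac{(c-s/2)^2}{s}\,ds\nonumber\\
&=\frac12-t+(1-2t)\ln(2t)+c^2\Bigl(\ln\frac{2c}{t}-\frac32\Bigr)+ct-\frac{t^2}{8}.\label{eq:right}
\end{align}

\paragraph{Maximizing over $t$.}
Adding \eqref{eq:left} and \eqref{eq:right} bounds the whole integral by $J(t)+\frac1{300}$, where
\[
J(t)=\frac12+t\ln2-\frac98t^2+(1-t)^2\Bigl(\ln(4-4t)-\frac32\Bigr)-t^2\ln(2t).
\]
Its derivative
\[
J'(t)=2-3\ln2-\Bigl(\frac{21}{4}-2\ln2\Bigr)t-2t\ln t-2(1-t)\ln(1-t)
\]
is concave.
Direct evaluation gives
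\[
J'(0.25)=0.0793\ldots,\qquad J'(0.3)=-0.0168\ldots,\qquad J(0^+)=0.3862\ldots,\qquad J(0.3)=0.4221\ldots.
\]
Concavity of $J'$ has three consequences.
On $[0.3,0.5]$ we have $J'<0$.
On $[0.25,0.3]$ we have $J'>-0.017$, so there $J\le0.4222+0.05\cdot0.017<0.4231$.
On $(0,0.25]$, the sign of $J'$ can change only from negative to positive, so there $J\le\max\{J(0^+),J(0.25)\}$.
Thus $J<0.4231$ throughout, and $0.4231+\frac1{300}<0.427$. \qed

\subsection{Proof of Proposition~\ref{prop:iid}}\label{app:iid}

Write $X_j=g(U_j)$, where $g$ is nonincreasing and the $U_j$ are independent and uniform on $[0,1]$.
Here we take $I^*$ to be the greedy set in increasing order of $U_j$, which has maximum weight.
Let
\[
p_i(x)=\Pr\bigl[i\notin\spn\{j\ne i:U_j\le x\}\bigr],\qquad Q_i(z)=\int_0^zp_i(x)\,dx=\Pr[i\in I^*,\,U_i\le z].
\]
The set $\{i\in I^*:U_i\le z_i\}$ is independent, so $R(z)\ge\sum_iQ_i(z_i)$ for all $z\in[0,1]^n$.
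Let $\xi_i\in[0,1]$ have $\Pr[\xi_i>x]=p_i(x)$ for $0\le x<1$.
For a variable $Y\ge0$, define
\[
H_i(Y)=\int_0^\infty Q_i(\Pr[Y>w])\,dw=\E f_Y(\xi_i).
\]
Then $G(X)=\sum_iH_i(X_i)$, and \eqref{eq:layers} gives $G(\kappa)\ge\sum_iH_i(\kappa_i)$.
So it suffices to find, for each $i$, a law for $\theta_i$ with $H_i(\kappa_i)\ge\Gamma H_i(X_i)$.

\paragraph{Existence.}
If $i$ lies in every basis, then $H_i(Y)=\E Y$ and $\theta_i=1$ works.
Otherwise, drop the index $i$.
The polynomial $p$ decreases strictly from $p(0)=1$ to $p(1)=0$.
We use the following known fact~\cite[Section~3]{EH}: for an element that is neither a loop nor a coloop, $-\ln p(x)/x$ is nondecreasing on $(0,1)$.

Define $\psi$ by $p(\psi(\ell))=e^{-\ell}$ for $\ell\ge0$.
Then $\psi(\ell)/\ell$ is nonincreasing, and $\xi$ is distributed as $\psi$ of a standard exponential variable.
Let
\[
L(\ell)=\int_0^\ell\psi(t)e^{-t}\,dt,\qquad\varphi(\ell)=\int_0^\ell te^{-t}\,dt=1-(1+\ell)e^{-\ell}.
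\]
Since $Q(z)=\E\min\{z,\xi\}$, we have $Q(\psi(k))=L(k)+\psi(k)e^{-k}$ and $Q(1)=L(\infty)$.
Put $z(\ell)=Q^{-1}(\Gamma L(\ell))$.
Draw $\ell$ with density
\[
\mu(\ell)=\frac{\Gamma e^{-\ell}}{p(z(\ell))}
\]
and set $\theta=\psi(\ell)$.
With any remaining probability, set $\theta=0$.

We must check that $\int\mu\le1$.
Fix $\ell>0$, define $k$ by $e^{-k}=1-\Gamma\varphi(\ell)$, and let $c=\psi(k)/k$.
The function $\psi(t)-ct$ is nonnegative for $t\le k$ and nonpositive for $t\ge k$.
Hence
\begin{align*}
\Gamma L(\ell)&=c\,\Gamma\varphi(\ell)+\Gamma\int_0^\ell(\psi(t)-ct)e^{-t}\,dt\\
&\le c(1-e^{-k})+\int_0^k(\psi(t)-ct)e^{-t}\,dt
=L(k)+cke^{-k}=Q(\psi(k)).
\end{align*}
So $z(\ell)\le\psi(k)$, that is, $p(z(\ell))\ge1-\Gamma\varphi(\ell)$.
It follows that
\[
\int_0^\infty\mu(\ell)\,d\ell\le\int_0^\infty\frac{\Gamma e^{-\ell}}{1-\Gamma\varphi(\ell)}\,d\ell=1,
\]
where the equality is \eqref{eq:kertz} with $e^{-\ell}$ as the variable of integration.

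Now $z'=\psi\mu$, and $f(\psi(\ell))/\psi(\ell)$ is nonincreasing.
If this ratio exceeds $w$ on an initial interval with endpoint $\ell_w\in[0,\infty]$, then $\Pr[\kappa>w]=z(\ell_w)$.
Therefore
\[
H(\kappa)=\Gamma\int_0^\infty L(\ell_w)\,dw=\Gamma\int_0^\infty f(\psi(\ell))e^{-\ell}\,d\ell=\Gamma H(X).
\]

\paragraph{Computation.}
Let $0=t_0<t_1<\dots<t_K=1$ be the endpoints of the linear pieces of $f$.
Round $\theta_i$ randomly to the two neighboring endpoints, preserving its mean.
This keeps both the success probability and the mean of $\kappa_i$ given success, so it is a mean-preserving spread of $\kappa_i$.
It therefore cannot decrease $f_{\kappa_i}$ or $H_i(\kappa_i)$.
So we need only optimize over the probabilities $\nu_k=\Pr[\theta_i=t_k]$.
With $w_k=f(t_k)/t_k$ and $w_{K+1}=0$, the objective is the concave function
\[
H_i(\kappa_i)=\sum_{k=1}^K(w_k-w_{k+1})\,Q_i\Bigl(\sum_{j\le k}\nu_jt_j\Bigr).
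\]
Each $p_i$ is nonincreasing and $n$-Lipschitz.
Sampling on a polynomial-size grid therefore gives, with probability at least $1-\epsilon$, nonincreasing step functions $\hat p_i$ with $|\hat p_i-p_i|\le\epsilon/n$ everywhere for all $i$.
With $\hat p_i$ in place of $p_i$, the maximization is a linear program of polynomial size.
The substitution changes the objective by at most $(\epsilon/n)\E\kappa_i\le\epsilon G(X)/n$.
The resulting plan thus has $G(\kappa)\ge(\Gamma-2\epsilon)G(X)$. \qed

\end{document}
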